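# Selberg's theorem without an Euler product: positive proportions of zeros on and off the critical line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a cusp form of any real weight on any subgroup of finite index in $SL_2(\mathbb Z)$, with an ordinary $q$-expansion. Exclude congruence forms of integral weight and unary theta series. We prove that a positive proportion of the zeros of $L(s,f)$ lie off the critical line. If the functional equation is symmetric, we prove that a positive proportion also lie on it. This covers half-integral weight, where the best known bound for the number of critical zeros was $\gg T$. The results also hold for the zeta functions of $\theta^\alpha$ with $0<\alpha<2$, $\alpha\ne1$.

## 1. Introduction

Let $k>0$ be real. Let $f$ be a holomorphic modular form of weight $k$, with a unitary multiplier system, on a subgroup of finite index in $SL_2(\mathbb Z)$. Assume that its Petersson norm is finite. This means that $f$ is cuspidal if $k\ge1$, and is automatic if $k<1$. Assume also that $f$ has period 1; other integral periods reduce to this by rescaling. Write
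$$f(z)=c_0+\sum_{n\ge1}a(n)n^{(k-1)/2}e^{2\pi inz},\qquad L(s)=L(s,f)=\sum_{n\ge1}a(n)n^{-s}.$$
By Hecke's theory, $L$ is holomorphic apart from a possible pole at $(k+1)/2$ and obeys the convexity bound. It has $\sim\pi^{-1}T\log T$ zeros with ordinates in $[T,2T]$.

Call $f$ **symmetric** if $\Lambda(s)=Q^s\Gamma(s+\frac{k-1}2)L(s)$ satisfies $\Lambda(s)=\epsilon\,\overline{\Lambda(1-\bar s)}$ for some $Q>0$ and $|\epsilon|=1$. This is the usual hypothesis in theorems of Hardy's type.

Let $\theta(z)=\sum_{n\in\mathbb Z}e^{2\pi in^2z}$. Call $f$ **classical** if $2k\in\mathbb Z$ and $f/\theta^{2k}$ is invariant under a congruence subgroup. Call $f$ **Eulerian** if it is classical of integral weight, or if $k\in\{\frac12,\frac32\}$ and $f$ is a linear combination of unary theta series $\sum_n\psi(n)n^{k-1/2}e^{2\pi idn^2z}$. In these cases $L$ is a linear combination of Euler products.

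### Previous results

Selberg proved that a positive proportion of the zeros of $\zeta(s)$ lie on the critical line. The known proportion now exceeds $2/3$ [AF]. His theorem was extended to Hecke eigenforms by Hafner [Haf], and to linear combinations of Euler products by Selberg, Rezvyakova [Re] and Lamzouri [La]. For such combinations Montgomery conjectured that almost all zeros lie on the line, and Bombieri and Hejhal [BH] proved this conditionally. All these proofs use Euler products.

Much less was known for non-Eulerian forms. In half-integral weight, Yoshida [Yo] found zeros off the line numerically. Infinitely many critical zeros were obtained in [M1, M2, Ki]. Ribeiro [R1] then obtained $\gg T$ of them, by a method of Lekkerkerker [Le].

Lagarias and Rains [LR] introduced $\zeta_\alpha(s)=\sum r_\alpha(n)n^{-s}$, where $\theta^\alpha=\sum r_\alpha(n)e^{2\pi inz}$. Ribeiro and Yakubovich [RY] proved Hardy's theorem for $\zeta_\alpha$ and for shifted combinations of it; see [R2] for quantitative versions. I know of no non-Eulerian form for which a positive proportion of the zeros had been placed either on or off the line.

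### New results

**Theorem 1.** *Suppose $f$ is not Eulerian. For large $T$ the following hold, with constants depending on $f$.*

1. $\displaystyle\int_T^{2T}|L(\tfrac12+it)|\,dt\asymp T\sqrt{\log T}$.
2. *If $f$ is symmetric, then $L(\frac12+it)$ has $\gg T\log T$ zeros of odd order with $T\le t\le2T$.*
3. *There is $C$ such that, for $C/\log T\le x\le1/C$, there are $\gg T/x$ zeros with real part $>\frac12+x$ and ordinate in $[T,2T]$. In particular, $\gg T\log T$ zeros lie off the critical line.*

**Corollary 2.** *Each of the following has a positive proportion of its zeros on its critical line and a positive proportion off it:*

- *$L(s,f)$ for any nonzero symmetric cusp form of half-integral weight $k\ge5/2$, including the additive twists in [Ki, R1] in these weights;*
- *$L(s,f)$ for any symmetric noncongruence cusp form;*
- *$\zeta_\alpha(s)$ for $0<\alpha<2$, $\alpha\ne1$.*

Since $\zeta_1(s)=2\zeta(2s)$, the last case shows that the Riemann hypothesis fails for a positive proportion of zeros as soon as $\alpha$ moves away from 1.

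**Corollary 3.** *If almost all zeros of $L(s,f)$ lie on the critical line, then $f$ is Eulerian.*

The constants are not explicit. We do not treat $\alpha>2$ or the shifted combinations of [RY].

### Method

Section 2 proves a uniform spectral gap for rational conjugates of a noncongruence multiplier. Section 3 deduces that $a(un)$ and $a(vn)$ are uncorrelated when $uv$ is not a square, with polynomial uniformity. Together with a sieve, this shows that near the critical line $L$ is close to a polynomial of bounded degree in the variables $p^{-it}$ with $p$ large (Section 5). Its $L^1$ and $L^2$ norms are therefore comparable, and critical zeros can be detected without a mollifier (Section 6). Zeros off the line come from a winding number argument (Section 7).

## 2. A uniform spectral gap

Let $\widetilde G$ be the group of pairs $(g,j)$, where $g\in GL_2^+(\mathbb R)$ and $j$ is holomorphic on $\mathbb H$ with $|j(z)|=(\det g)^{-k/2}|cz+d|^k$. It acts by $f|(g,j)=f(gz)/j(z)$. A tilde denotes a preimage in $\widetilde G$. Upper triangular matrices are lifted with $j>0$. Put $\mathsf n(\xi)=\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)$. For $g\in GL_2^+(\mathbb Q)$, let $\deg g$ be the determinant of its primitive integral multiple.

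A **germ** of weight $k\in\mathbb R$ is a finite-dimensional unitary representation $\tau$ of some $\widetilde\Gamma(M)$, $M\ge3$, in which $(1,u)$ acts as $u^{-1}$. We identify germs that agree at a deeper level. A germ is **irreducible** if it is irreducible at every level. Every germ is a sum of irreducible ones.

For $g\in GL_2^+(\mathbb Q)$ put $\tau^g(\gamma)=\tau(g\gamma g^{-1})$. If $2k\in\mathbb Z$, the **classical germ** is the multiplier of $\theta^{2k}$. It is fixed by every such $g$.

Germs of weight 0, such as $\operatorname{Hom}(\sigma,\tau)$, are representations of $\Gamma(M)$. A **section** of such a germ $\kappa$ is a measurable function on $\mathbb H$ with $\phi(\gamma z)=\kappa(\gamma)\phi(z)$ for all $\gamma$ in some $\Gamma(M')$. Integrals use the probability measure on $\Gamma(M')\backslash\mathbb H$, and matrices carry the Hilbert–Schmidt norm.

Let $e^{t\Delta}$ be the heat semigroup of $\mathbb H$. Then $\Pi=\lim_{t\to\infty}e^{t\Delta}$ is the projection onto constant sections. Define
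$$\mathcal E(\phi)^2=2\langle\phi-e^\Delta\phi,\phi\rangle=\mathbb E|\phi(z)-\phi(z')|^2,$$
where $z$ is uniform in a fundamental domain and $z'$ is one step of the heat kernel from $z$. We have $\mathcal E(\phi)\le2\|\phi\|_2$. For unitary-valued sections, $\mathcal E(\phi\psi)\le\mathcal E(\phi)+\mathcal E(\psi)$. The map $\phi\mapsto\phi\circ g$ takes sections of $\kappa$ to sections of $\kappa^g$ and preserves norms and $\mathcal E$.

Say that $\kappa$ has **gap** $c>0$ if $\mathcal E(\phi)\ge c\|\phi-\Pi\phi\|_2$ for all $L^2$ sections of all levels.

**Lemma 2.1.** *Every germ of weight 0 has a gap.*

*Proof.* For the trivial germ this is Selberg's $3/16$ theorem. Applying that case to indicator functions of level sets gives, for scalar $F$,
$$\Big\|F-\int F\Big\|_1\ll\mathbb E|F(z)-F(z')|.$$

Let $D=\dim\kappa$. Let $W_{M'}$ be the spectral subspace of $1-e^\Delta$ for $[0,\varepsilon]$ at level $M'$. Suppose it contains orthonormal $\phi_0,\dots,\phi_D$. The inequality above shows that the pointwise inner product $\langle\phi_a(z),\phi_b(z)\rangle$ is within $O(\sqrt\varepsilon)$ of $\delta_{ab}$ in $L^1$. If $\varepsilon$ is small in terms of $D$, the Gram matrix is then invertible at some $z$, which is impossible.

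So $\dim W_{M'}\le D$ at every level. These spaces increase under divisibility, so they stabilize. Only finitely many spectral values therefore occur in $[0,\varepsilon]$ over all levels. The value 0 corresponds to constants. ∎

**Lemma 2.2.** *Let $\sigma,\tau$ be irreducible of the same weight. Suppose $\operatorname{Hom}(\sigma^g,\tau)$ has a section with $\|\phi\|_2=1$ and $\mathcal E(\phi)\le\varepsilon$, where $\varepsilon$ is small. Then it has a unitary-valued section with $\mathcal E\ll\varepsilon$. The constants do not depend on $g$.*

*Proof.* By Selberg's theorem, $|\phi|=1+O(\varepsilon)$ in $L^2$. Hence $\phi_1=\phi/\max(1,|\phi|)$ is within $O(\varepsilon)$ of $\phi$. The sections $\phi_1\phi_1^*$ and $\phi_1^*\phi_1$ have $\mathcal E\ll\varepsilon$. Apply Lemma 2.1 to $\operatorname{End}\tau$ and $\operatorname{End}\sigma$. By Schur's lemma, these two sections are within $O(\varepsilon)$ of $I/\dim\tau$ and $I/\dim\sigma$.

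So the dimensions are equal, say to $D$, and the unitary polar factor of $\phi_1$ is within $O(\varepsilon)$ of $\sqrt D\,\phi_1$. Where this factor is not unique, choose it measurably on a fundamental domain. ∎

For a germ $\tau$ at a fixed level $M$, let $L^2(\tau)$ be the space of functions on $\widetilde{SL_2(\mathbb R)}$ with $\phi(\gamma h)=\tau(\gamma)\phi(h)$ that are square-integrable on the quotient. The universal cover of $SL_2(\mathbb R)$ acts on it by right translation.

**Lemma 2.3.** *Let $\deg g_n\to\infty$, and scale $g_n$ to determinant 1. Let $\Psi_n$ be uniformly bounded sections of $\operatorname{Hom}(\tau^{g_n},\tau)$ with $\mathcal E(\Psi_n)\to0$. If $\phi\in L^2(\tau)$ is orthogonal to the invariant vectors, then for all $\phi'\in L^2(\tau)$,*
$$b_n(\phi,\phi'):=\int\langle\Psi_n(h\cdot i)\,\phi(g_nh),\phi'(h)\rangle\,dh\longrightarrow0 .$$

*Proof.* The forms $b_n$ are uniformly bounded. Let $K$ be the operator of a weak limit point. Equidistribution of Hecke correspondences [EO] gives
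$$\int|\phi(g_nh)|\,|\phi'(h)|\,dh\to\|\phi\|_1\|\phi'\|_1$$
for all $\phi,\phi'$. So $|\langle K\phi,\phi'\rangle|\ll\|\phi\|_1\|\phi'\|_1$. Thus $K$ has a bounded kernel and is compact.

Let $D_n(h)$ be the $L^2$ distance between the lift of $\Psi_n$ to the group and its right translate by $h$. It is subadditive, and $\mathcal E(\Psi_n)^2$ is the integral of $D_n^2$ against a positive continuous density. Hence $D_n(h)\ll_h\mathcal E(\Psi_n)\to0$. Testing on bounded $\phi,\phi'$ shows that $K$ commutes with right translations.

The eigenspaces of $K^*K$ with nonzero eigenvalue are thus finite-dimensional unitary representations, and so are trivial. Therefore $K$ kills the orthogonal complement of the invariant vectors. ∎

The next lemma follows the line of argument of Serre and of Deligne [De]; a related use of the congruence subgroup property appears in [CDT]. We need two known results.

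* **Mennicke, Serre [Se].** A noncentral normal subgroup of a congruence subgroup $\Lambda$ of $SL_2(\mathbb Z[1/p])$ is a congruence subgroup.
* **Moore [Mo].** The topological central extensions of $SL_2(\mathbb A_{\mathbb Q})$ by $U(1)$ that split over $SL_2(\mathbb Q)$ form a group of order 2.

In $\Lambda$, some $\mathsf n(m)\ne1$ is conjugate to a higher power of itself. Its image in a finite-dimensional unitary representation therefore has finite order. So the first result gives:

(∗) *Every finite-dimensional unitary representation of $\Lambda$ is trivial on a congruence subgroup.*

**Lemma 2.4.** *Let $\tau$ be irreducible of level $M$, and let $p\nmid M$. If $\tau^{\mathsf n(M/p)}\cong\tau$, then $\tau$ is classical.*

*Proof.* Let $\Lambda$ be generated by $\Gamma(M)$ and $\mathsf n(M/p)$. It fixes the isomorphism class of $\tau$. By strong approximation and the maximality of $SL_2(\mathbb Z_p)$ in $SL_2(\mathbb Q_p)$, it is the principal congruence subgroup of level $M$ in $SL_2(\mathbb Z[1/p])$. Its closure in $SL_2(\mathbb A_{\rm fin})$ is $SL_2(\mathbb Q_p)\times K$ with $K$ compact.

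The intertwiners $\tau\to\tau^g$, $g\in\Lambda$, are unique up to scalars. They define a unitary representation of $\Lambda$ that extends $\operatorname{End}\tau$. By (∗), $\tau$ is scalar on a congruence subgroup. So $\dim\tau=1$.

We now use a general construction. Suppose a group $\Lambda'\subset SL_2(\mathbb Q)$ contains a congruence subgroup and fixes a one-dimensional germ $\rho$. At a deep level, $\widetilde\Gamma(M')=\ker\rho\times U(1)$. Give $\ker\rho\cong\Gamma(M')$ the congruence topology. Since $\rho$ is fixed, this defines a group topology on $\widetilde{\Lambda'}$. Its completion $E(\rho)$ is a central extension of the closure of $\Lambda'$ by $U(1)$.

The construction is multiplicative in $\rho$ and compatible with conjugation. A continuous splitting of $E(\rho)$ gives a multiplier system on all of $\Lambda'$ whose germ is $\rho$, because $U(1)$ has no small subgroups.

The extension $E(\tau)$ splits over $K$. Since $SL_2(\mathbb Q_p)$ is perfect, its preimage $E_p$ commutes with the lift of $K$. So $E(\tau)=E_p\times K$. Now let $g\in SL_2(\mathbb Q)$. Conjugation by $g$ is inner on $SL_2(\mathbb Q_p)$, so $E(\tau^g)\cong E_p\times g^{-1}Kg$. Thus $E(\tau^g\tau^{-1})$ splits for the group $\Lambda\cap g^{-1}\Lambda g$, and $\tau^g\tau^{-1}$ is the germ of a character of that group. By (∗) this germ is trivial. Hence all of $SL_2(\mathbb Q)$ fixes $\tau$.

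Finally take $\Lambda'=SL_2(\mathbb Q)$. The extension $E(\tau)$ and the weight $k$ extension of $SL_2(\mathbb R)$ agree over $SL_2(\mathbb Q)$. Their difference therefore lies in Moore's group. If this class is trivial, then $k\in\mathbb Z$ and $\tau$ comes from a character of the perfect group $SL_2(\mathbb Q)$, so $\tau$ is classical. The germ of $\theta$ gives the nontrivial class, as its weight is not an integer. Dividing by it settles the remaining case. ∎

**Theorem 2.5.** *Let $\sigma,\tau$ be irreducible germs of weight $k$, with $\tau$ not classical. There are $M_0$ and $c>0$ with the following property. If $\deg g$ has a prime factor not dividing $M_0$, then every section of $\operatorname{Hom}(\sigma^g,\tau)$ satisfies $\mathcal E(\phi)\ge c\|\phi\|_2$.*

*Proof.* Suppose not, and let $M$ be a common level. By Lemma 2.2 there are primes $p\to\infty$, elements $g_p$ with $p\mid\deg g_p$, and unitary sections $\psi_p$ of $\operatorname{Hom}(\sigma^{g_p},\tau)$ with $\mathcal E(\psi_p)\to0$.

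Up to a scalar, $g_p=\gamma\operatorname{diag}(N_p,1)\gamma'$ with $\gamma,\gamma'\in SL_2(\mathbb Z)$. Pass to a subsequence on which $\gamma,\gamma'$ are fixed modulo $M$, and replace $\sigma,\tau$ by conjugates. We may then assume $g_p=\operatorname{diag}(N_p,1)$.

Put $u_p=\mathsf n(M/p)$. Then $g_pu_pg_p^{-1}\in\Gamma(M)$, so there is a constant unitary isomorphism $J_p:\sigma^{g_pu_p}\to\sigma^{g_p}$. Hence
$$\phi_p=\psi_p\,J_p\,(\psi_p\circ u_p)^{-1}$$
is a unitary section of $\operatorname{Hom}(\tau^{u_p},\tau)$, and $\mathcal E(\phi_p)\to0$.

Let $p,q$ be two primes in the sequence. Since $u_p$ and $u_q$ commute,
$$\Theta=\phi_q\,(\phi_p\circ u_q)\,(\phi_q\circ u_p)^{-1}\phi_p^{-1}$$
is a unitary section of $\operatorname{End}\tau$. It has $\mathcal E(\Theta)\le2\mathcal E(\phi_p)+2\mathcal E(\phi_q)$. By Lemma 2.1 it is close to a constant scalar. So $|\int\operatorname{tr}\Theta|\ge\frac12$ once $p$ and $q$ are large.

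Fix a large $p$ and put $\kappa=\operatorname{Hom}(\tau^{u_p},\tau)$. The maps $\Psi_q:A\mapsto\phi_qA(\phi_q\circ u_p)^{-1}$ are unitary sections of $\operatorname{Hom}(\kappa^{u_q},\kappa)$, and $\mathcal E(\Psi_q)\to0$. In the notation of Lemma 2.3,
$$\int\operatorname{tr}\Theta=b_q(\phi_p,\phi_p).$$
This does not tend to 0, so $\kappa$ has a nonzero constant section. Thus $\tau^{u_p}\cong\tau$, contradicting Lemma 2.4. ∎

## 3. Decorrelation of the coefficients

Let $\mathcal M_k$ be spanned by the components of holomorphic vectors $\mathbf f$ such that $\mathbf f|\gamma=\tau(\gamma)\mathbf f$ for a germ $\tau$ and $y^k|\mathbf f|^2$ is integrable. Here $y=\operatorname{Im}z$. This space is stable under $GL_2^+(\mathbb Q)$. It contains the forms of Section 1, as one sees by inducing the multiplier.

Put $\operatorname{ht}(z)=\max_{\gamma\in SL_2(\mathbb Z)}\operatorname{Im}\gamma z$. The expansions at the cusps give
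$$y^k|\mathbf f(z)|^2\ll\operatorname{ht}(z)^\vartheta,\qquad\vartheta=k\ \text{ if }k<1,\qquad\vartheta=0\ \text{ otherwise}.\tag{1}$$
So $y^k\mathbf f\,\mathbf f'^*$ is a section of $\operatorname{Hom}(\tau',\tau)$ lying in $L^q$, for some $q=q(k)\in(1,2)$. For a germ with gap $c$, interpolation between $L^1$ and $L^2$ gives
$$\|e^{t\Delta}\Phi-\Pi\Phi\|_q\le2e^{-c't}\|\Phi\|_q,\qquad c'=c'(c,q)>0.\tag{2}$$

Define $\langle f,f'\rangle=\lim_{t\to\infty}e^{t\Delta}(y^kf\bar f')$. This is an invariant Hermitian form on $\mathcal M_k$, and it extends the normalized Petersson product. It is positive definite. Indeed, suppose $f=v^*\mathbf f$ has norm 0, and let $v_j$ be an orthonormal basis of the span of the $\tau(\gamma)v$. Then the invariant function $y^k\sum_j|v_j^*\mathbf f|^2$ has integral 0.

By Schur's lemma, $\mathcal M_k$ is the orthogonal sum of two invariant subspaces. One consists of the classical forms. The other, $\mathcal N_k$, comes from the nonclassical irreducible germs.

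Let $f\in\mathcal M_k$ have period 1. Let $U_u$ replace $a(n)$ by $a(un)$, and let $Q_d$ keep the terms with $d\mid n$. Precisely,
$$Q_dU_uf=\frac1{d\sqrt u}\sum_{j=0}^{du-1}f\Big|\begin{pmatrix}1&j/d\\0&u\end{pmatrix}=d^{-1/2}\,(U_{du}f)|\operatorname{diag}(d,1).\tag{3}$$
Each $Q_d$ is an orthogonal projection.

**Lemma 3.1.** $\|Q_df\|\to0$ *as* $d\to\infty$.

*Proof.* Let $\deg g_n\to\infty$ and put $C_n=\Pi(y^k(\mathbf f|g_n)\mathbf f^*)$. The lift $\phi(h)=(\mathbf f|h)(i)$ has nonzero weight under rotations, so it is orthogonal to the invariant vectors. Lemma 2.3 with $\Psi_n=C_n^*$ gives $|C_n|^2\to0$. Hence $\langle f|g,f\rangle\to0$ as $\deg g\to\infty$. Now use $\|Q_df\|^2=d^{-1}\sum_{j\bmod d}\langle f|\mathsf n(j/d),f\rangle$. ∎

Let $y_t$ be the height of Brownian motion on $\mathbb H$, with $y_0$ uniform in $[1,2]$. Then $\log(y_t/y_0)$ is normal with mean $-t$ and variance $2t$. Put
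$$W_N(r)=\frac25\int_{\frac12\log N}^{3\log N}\mathbb E\big[(ry_t)^ke^{-4\pi ry_t}\big]\,dt .$$
The occupation density of $\log(y_t/y_0)$ over all $t>0$ is $\min(1,e^{-u})$, and $\mathbb E\,y_t^{-2}\le e^{6t}$. So, for large $N$,
$$0\le W_N(r)\ll_k\min(1,N^{18}r^{-2}),\qquad W_N(r)\gg_k1\quad(N\le r\le N^2).\tag{4}$$

Call $f$ **$M$-pure** if there are $A,\eta>0$ such that the following hold for all $d,u,v$ prime to $M$.

**(P1)** $\displaystyle\sum_{r\equiv0\ (d)}a(ur)\overline{a(vr)}\,\frac{W_N(r)}r=\frac{\log N}d\,\langle U_{du}f,U_{dv}f\rangle+O\big((duv)^AN^{-\eta}\big)$.

**(P2)** $\langle U_uf,U_vf\rangle=0$ unless $uv$ is a square, and $\|U_uf\|=\|f\|$ for squarefree $u$.

In half-integral weight, decorrelation of this kind goes back to Duke and Iwaniec [DI].

**Proposition 3.2.** *Let $f\in\mathcal M_k$ have period 1. Then (P1) holds with $d=u=v=1$. Moreover, $f$ is the sum of an Eulerian form $f_0$ and finitely many forms $F$ of period 1, each of which has an $M$ such that:*

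*(a) $F$ is $M$-pure, and $\|U_{p^2}F\|\ll1$ for $p\nmid M$;*

*(b) if $M\mid M'$ and $b\mid M'^\infty$, then $F_b=\prod_{p\mid M'}(1-Q_p)\,U_bF$ is $M'$-pure.*

*Proof.* We first derive (P1) from a uniform gap. By (3), the function $y^k\,Q_dU_uf\cdot\overline{Q_dU_vf}$ is a combination of $(duv)^{O(1)}$ entries of sections
$$y^k(\mathbf f|g_1)(\mathbf f'|g_2)^*,\qquad g_1=\begin{pmatrix}1&j/d\\0&u\end{pmatrix},\quad g_2=\begin{pmatrix}1&j'/d\\0&v\end{pmatrix}.$$
These sections have level $\ll(duv)^{O(1)}$ and bounded $L^q$ norm. Suppose their germs have a uniform gap. Apply $e^{t\Delta}$, integrate over $[0,1]\times[1,2]$, and use (2). This gives
$$\sum_{r\equiv0\ (d)}\frac{a(ur)\overline{a(vr)}}r\,\mathbb E\big[(ry_t)^ke^{-4\pi ry_t}\big]=\langle Q_dU_uf,Q_dU_vf\rangle+O\big((duv)^Ae^{-c't}\big).$$
Constant terms occur only if $k<1$. They are absorbed in the error because $\mathbb E\,y_t^k\ll e^{-k(1-k)t}$. Integrating in $t$ gives (P1). For $d=u=v=1$, Lemma 2.1 supplies the gap.

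The classical and nonclassical parts of $f$ both have period 1. We treat them separately.

*The nonclassical part $F$.* Choose $M$ so that Theorem 2.5 applies to all pairs of germs occurring in $F$. Both $F$ and $F_b$ are combinations of finitely many $F|h$ with $\deg h\mid M'^\infty$; for $F$ itself take $M'=M$.

The matrix $g_2g_1^{-1}$ is proportional to $\left(\begin{smallmatrix}du&j'-j\\0&dv\end{smallmatrix}\right)$. Unless $g_1=g_2$, its degree has a prime factor not dividing $M'$. The same is then true of every $h'g_2g_1^{-1}h^{-1}$. Theorem 2.5 gives a uniform gap and shows that there are no constant sections. For $g_1=g_2$ use Lemma 2.1. This proves (P1). It also shows that the $U_uF$ are pairwise orthogonal, each of norm $\|F\|$, and likewise for $F_b$.

*The classical part.* It is Eulerian if $k\in\mathbb Z$, and also if $k=\frac12$, by the Serre–Stark theorem. Otherwise it is a sum of unary theta series and of forms $F\in S_k(\Gamma_0(M),\chi)$, $4\mid M$, that are eigenforms of all $T(p^2)$ with $p\nmid M$ and have cuspidal Shimura lift [Sh, Ci]. Each $F_b$ also has a character, and its level divides a power of $M'$. Selberg's $3/16$ theorem gives (P1).

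The operator $U_u$ multiplies the character by $\left(\frac{4u}\cdot\right)$ and adds only primes dividing $u$ to the level [Sh, §1]. This gives the orthogonality in (P2).

For the norms in (P2), it suffices to show that $U_p$ preserves the norm of any form $F$ with a character and level prime to $p$. By (3),
$$\|U_pF\|^2=\sum_{j\bmod p}\langle F|\mathsf n(j/p),F\rangle .$$
For $p\nmid j$, the matrices $\mathsf n(j/p)$ occur among the coset representatives of $T(p^2)$, with multiplier a constant times $\left(\frac jp\right)$ [Sh, proof of Theorem 1.7]. All cosets in a double coset contribute equally to the inner product with $F$. So $\left(\frac jp\right)\langle F|\mathsf n(j/p),F\rangle$ is independent of $j\ne0$, and the terms with $j\neq0$ cancel.

Finally, the Hecke relation is
$$a(p^2n)=\Big(\lambda_p-\epsilon_p\big(\tfrac np\big)p^{-1/2}\Big)a(n)-\chi(p)^2a(n/p^2),$$
where $|\epsilon_p|=1$, and $|\lambda_p|\le2$ by Deligne's bound. Hence $\|U_{p^2}F\|\le4\|F\|$. ∎

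## 4. Mean squares

This section uses the classical Fourier transform method, as in [Le, R1].

**Lemma 4.1.** *Let $f\in\mathcal M_k$ have period 1. Then $\sum_{n\le N}|a(n)|^2\ll N$, and*
$$\int_{-T}^T|L(\tfrac12+x+it)|^2dt\ll T\min(\log T,1/x)\qquad(0\le x\le k/4,\ T\ge2).\tag{5}$$
*If $f$ is symmetric, there is a real function $\Xi(t)$, equal to $L(\frac12+it)$ times a smooth factor of modulus $\asymp1$ on $[T,2T]$, such that*
$$\int_{\mathbb R}\Big|\int_t^{t+h}\Xi\Big|^2dt\ll Th\qquad(0<h\le1).\tag{6}$$

*Proof.* Let $y\le3<H$. If $\operatorname{ht}(\xi+iy)>H$, then $\xi$ is within $c^{-1}\sqrt{y/H}$ of a fraction with denominator $c\le(Hy)^{-1/2}$. Such $\xi\in[0,1]$ have measure $O(1/H)$. Hence
$$\int_0^1\operatorname{ht}(\xi+iy)^\vartheta\,d\xi\ll1 .$$
The coefficient bound follows from (1) and Parseval's identity.

Let $c_1z^{-k}$ be the constant term of $f$ at the cusp 0. Put
$$g(u)=y^{k/2}\big(f(z)-c_0-c_1z^{-k}\big),\qquad z=-e^{u-i/T}.$$
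We claim that
$$\int_{u_0}^{u_0+1}|g(u)|^2du\ll\min\big(1,e^{-k(|u_0|-\log T)}\big).\tag{7}$$
For $0\le u_0\le\log T$, the path stays within bounded hyperbolic distance of a horizontal segment of length $\gg1$ and height at most 3. The bound just proved then applies. For $u_0>\log T$, use the expansion at $\infty$. For $u_0<0$, use $z\mapsto-1/z$.

Put $v=s+\frac{k-1}2$. Rotating the contour in Hecke's integral gives, for $0<\operatorname{Re}v<k$,
$$\int_{\mathbb R} g(u)e^{(s-1/2)u}du=(\sin\tfrac1T)^{k/2}(2\pi)^{-v}\,\Gamma(v)\,e^{-iv(\pi/2-1/T)}L(s).$$
For $\operatorname{Im}s\in[T,2T]$, the factor multiplying $L(s)$ has modulus $\asymp T^{\operatorname{Re}s-1}$. Plancherel's theorem and (7) give the bound in (5) on $[T,2T]$. Sum dyadically, and use $\overline{f(-\bar z)}$ for negative $t$.

If $f$ is symmetric, then $\Xi(t)=c\sqrt T(2\pi Q)^{it}\int g(u)e^{itu}du$ is real for a suitable $|c|=1$. By Plancherel and (7), the left side of (6) is
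$$\ll T\int|g(u)|^2\min\big(h,|u+\log2\pi Q|^{-1}\big)^2du\ll Th.\qquad∎$$

## 5. A limit theorem near the critical line

Fix a non-Eulerian $f$. With $f_0$ as in Proposition 3.2, put $f^*=f-f_0\ne0$, and let $a^*(n)$ be its coefficients.

A **scaling sequence** is a sequence of pairs $(T,x)$ with $x\to0^+$ and $x\log T\to\infty$. Put $X=e^{1/x}=T^{o(1)}$. Let $\omega$ be completely multiplicative, with the $\omega(p)$ independent and uniform on the unit circle. Let $\omega_t(n)=n^{-it}$, and let $\mathbb E_T$ be the average over $t\in[T,2T]$. We compare
$$G_t(w)=\sqrt x\,L(\tfrac12+xw+it,f)\qquad\text{and}\qquad\mathcal F_x(w)=\sqrt x\sum_n\frac{a^*(n)\omega(n)}{n^{1/2+xw}}.$$
By Lemma 4.1, for fixed $\sigma\ge1$ and $0\le\alpha<\beta\le\infty$,
$$x\sum_{X^\alpha\le n\le X^\beta}|a^*(n)|^2n^{-1-2x\sigma}\ll\int_\alpha^\beta e^{-2\sigma u}du+o(1).\tag{8}$$

### 5.1 Factorization of typical indices

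For a set $\mathcal A$ of integers put
$$\mu_N(\mathcal A)=\frac1{\log N}\sum_F\ \sum_{n\in\mathcal A\cap[N,N^2]}\frac{|a_F(n)|^2}n,$$
where $F$ runs over the summands of $f^*$ in Proposition 3.2. By that proposition and (4), there is $\eta\in(0,1)$ such that
$$\mu_N(d\mathbb Z)\ll1/d\tag{9}$$
whenever $d\le N^\eta$ is prime to $M$ and is squarefree or the square of a prime. Here $M$ is a common multiple of the moduli of the summands.

Let $M\le Y<Z\le N^{\eta/2}$. Write $n=bmr$, where the prime factors of $b$, $m$ and $r$ lie in $[2,Y]$, $(Y,Z]$ and $(Z,\infty)$ respectively.

**Lemma 5.1.** *Given $Y$, there is $B$ such that the following holds for large $N$ and every $J\ge1$. Outside a set of $\mu_N$-measure $O(1/Y+1/J)$, we have $b\le B$, $m$ is squarefree, and $m\le Z^J$.*

*Proof.* For fixed $p^j$, apply (P1) with $d=u=v=1$ to $Q_{p^j}F$. This gives $\mu_N(p^j\mathbb Z)\ll\sum_F\|Q_{p^j}F\|^2+o(1)$. By Lemma 3.1, we can therefore choose $B$ so that $b>B$ has measure at most $1/Y$.

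By (9), the $n$ with non-squarefree $m$ have measure $O(1/Y)$. Also by (9), the function $\sum_{p\mid m}\log p$ has $\mu_N$-integral $O(\log Z)$. Now apply Markov's inequality. ∎

We use this on the blocks $N=N_i=X^{2^i}$, $i\in\mathbb Z$. For sets $\mathcal A$ depending on $x$, (8) gives
$$\limsup_{x\to0}\ x\sum_{n\in\mathcal A}|a^*(n)|^2n^{-1-2x}\ll\sum_i2^ie^{-2^i}\limsup_{x\to0}\mu_{N_i}(\mathcal A).\tag{10}$$

### 5.2 Approximation by polynomials of bounded degree

Fix $\delta>0$ and put $Z=X^\delta$. A family $P=P_x(\omega)$ is **$\delta$-tame** if there is a constant $K$ such that
$$P=\sum_{r\le X^K}A_r\,\omega(r),\qquad\sum_r|A_r|^2\le K\quad\text{for every }\omega .$$
Here $r$ has only prime factors $>Z$. Each $A_r$ is a linear combination of the $\omega(n)$ with $n\le X^K$ having only prime factors $\le Z$. Linear combinations of $\delta$-tame families are $\delta$-tame.

The idea of conditioning on small primes and sieving the rest is familiar from Harper's work [Har].

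**Lemma 5.2.** *Let $\operatorname{Re}w\ge1$ and $\varepsilon>0$. For every small enough $\delta$ there is a $\delta$-tame $P$ with $\limsup_{x\to0}\|\mathcal F_x(w)-P\|_2^2\ll\varepsilon$.*

*Proof.* Fix $Y,J\ge1/\varepsilon$ with $Y\ge M$, and take $B$ from Lemma 5.1. Let $P$ consist of the terms $n=bmr$ of $\mathcal F_x(w)$ with $b\le B$, $m\le Z^J$ squarefree, and $X^\varepsilon\le r\le X^{1/\varepsilon}$. For small $\delta$, the error bound follows from (8), (10) and Lemma 5.1.

To prove tameness, it suffices to treat one summand $F$, one value of $b$, and one block $N\le r\le N^2$ with $X^\varepsilon\le N\le X^{1/\varepsilon}$. Put $M'=M\prod_{p\le Y}p$, and let $c(n)$ be the coefficients of $F_b$.

For each $m$ take Selberg's sieve weights $\lambda_m(d)$, supported on squarefree $d\le Z$ prime to $mM'$. They satisfy $\lambda_m(1)=1$, $|\lambda_m(d)|\le1$, and
$$0\le\sum_{d,d'}\frac{\lambda_m(d)\lambda_m(d')}{[d,d']}\le\frac{mM'}{\varphi(mM')\log Z}.$$
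If $r$ has no prime factor $\le Z$, then $\sum_{d\mid r}\lambda_m(d)=1$. So by (4),
$$\sum_{N\le r\le N^2}|A_r|^2\ll x\sum_{r\ge1}\frac{W_N(r)}r\,\Big|\sum_m\frac{c(mr)\,\omega(m)}{m^{1/2+xw}}\sum_{d\mid r}\lambda_m(d)\Big|^2 .$$

Expand the square and apply (P1). The errors total $O(Z^{O(J)}N^{-\eta'})$, where $\eta'>0$ and the implied constants depend on $F_b$ but not on $\delta$. This is $o(1)$ for small $\delta$.

If $m\ne m'$, then $mm'$ is not a square, so the main term vanishes by (P2). If $m=m'$, then $m[d,d']$ is squarefree. The main terms therefore total
$$\ll\frac{x\log N}{\log Z}\sum_m\frac1{\varphi(m)}\le\frac{x\log N}{\log Z}\prod_{p\le Z}\Big(1+\frac1{p-1}\Big)\ll1,$$
uniformly in $\omega$. ∎

### 5.3 From $\omega$ to $n^{-it}$

Call $V$ **short** if it is a linear combination of the $\omega(u)\overline{\omega(v)}$ with $u,v\le X^{O(1)}$. Its frequencies $\log(u/v)$ are $T^{-o(1)}$-separated. So along a scaling sequence,
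$$\mathbb E_T|V(\omega_t)|^2=(1+o(1))\|V\|_2^2,\qquad\mathbb E_TV(\omega_t)=\mathbb EV+o(\|V\|_2).\tag{11}$$

Moments need not determine the law of a tame polynomial, so a further argument is needed. The next lemma is an analogue of Kane's theorem on bounded independence [Ka]. Its proof adapts Segal's use of hypercontractivity to prove essential self-adjointness.

**Lemma 5.3.** *Let $P$ be tame. Then $\|P\|_q\ll_q1$ for every $q<\infty$. Along a scaling sequence, $\operatorname{Re}P(\omega_t)$ and $\operatorname{Re}P(\omega)$ have the same limit laws.*

*Proof.* First fix the $\omega(p)$ with $p\le Z$, and take norms in the variables $\omega(p)$ with $Z<p\le X^K$. All bounds will be uniform in the fixed variables and in $x$.

Give the monomial $\prod\omega(p)^{j_p}$ degree $\sum|j_p|$. Let $\mathsf T_\rho$ multiply terms of degree $j$ by $\rho^j$; this is convolution with a product of Poisson kernels. Weissler's theorem [We] and tensorization give
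$$\|\mathsf T_\rho V\|_{1+\rho^{-2}}\le\|V\|_2\qquad(0<\rho<1).$$
Since $P$ has degree at most $D=K/\delta$, its moments are bounded.

Let $S=\operatorname{Re}P$, fix $\lambda\notin\mathbb R$, and put $R=(S-\lambda)^{-1}$. This is a bounded Lipschitz function of $S$. Therefore
$$\|R-\mathsf T_\rho R\|_4^4\ll\|R-\mathsf T_\rho R\|_2^2\ll\langle S,S-\mathsf T_\rho S\rangle\ll1-\rho^D .$$
Given $\varepsilon>0$, choose $\rho<1$ so that $\|(S-\lambda)(R-\mathsf T_\rho R)\|_2\le\varepsilon$.

Let $\Pi_J$ be the projection onto degrees $\le J$, and put $q=1+1/\rho>2$. Then
$$\|(1-\Pi_J)\mathsf T_\rho R\|_q\le\|(1-\Pi_J)\mathsf T_{\sqrt\rho}R\|_2\ll\rho^{J/2}.$$
By Hölder's inequality, for large fixed $J$ the polynomial $V=\Pi_J\mathsf T_\rho R$ satisfies $\|(S-\lambda)V-1\|_2\le2\varepsilon$.

We next make $V$ depend polynomially on the small primes. Among polynomials of degree $\le J$, the norm $\|(S-\lambda)V-1\|_2$ is minimized by
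$$V=C^{-1}\Pi_J(S-\bar\lambda),\qquad C=\Pi_J|S-\lambda|^2\Pi_J .$$
By hypercontractivity, the spectrum of $C$ on this space lies in a fixed interval $[(\operatorname{Im}\lambda)^2,O(1)]$. Replace $C^{-1}$ by a fixed polynomial in $C$ that approximates it closely on this interval. The resulting $V$ satisfies $\|(S-\lambda)V-1\|_2\le3\varepsilon$. It has bounded degree in the $A_r$ and $\bar A_r$, so it is short as a function of all the variables.

Pointwise, $|R-V|\le|(S-\lambda)V-1|/|\operatorname{Im}\lambda|$. Apply (11) to $V$ and to $(S-\lambda)V-1$. This gives $\mathbb E_TR=\mathbb ER+O_\lambda(\varepsilon)+o(1)$. Both families of laws are tight, and their Stieltjes transforms have the same limits. ∎

**Proposition 5.4.** *Every scaling sequence has a subsequence along which $G_t$ and $\mathcal F_x$ converge in law, locally uniformly on $\operatorname{Re}w>1$, to the same random holomorphic function $G$. For real $A\ge2$,*
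$$\mathbb E|G(A)|^2\ll A^{-1},\qquad\mathbb E|G(A)|\gg A^{-1/2}.\tag{12}$$

*Proof.* By (5), $\mathbb E_T|G_t(w)|^2\ll1+|\operatorname{Im}w|$ for bounded $\operatorname{Re}w\ge\frac12$. Together with (8), this gives tightness of both families. The possible pole of $G_t$ leaves every compact set. It remains to compare finite-dimensional distributions.

*Truncation.* Let $\operatorname{Re}w\ge1$ and $\psi_K(u)=(K+1-u)_+-(K-u)_+$. Then
$$\sqrt x\sum_n\frac{a(n)\omega_t(n)}{n^{1/2+xw}}\,\psi_K(x\log n)=\frac1{2\pi i}\int_{(1/x)}G_t(w+v)\,\frac{e^{(K+1)v}-e^{Kv}}{v^2}\,dv .$$
Move the line to $\operatorname{Re}v=-\frac12$. The pole at $v=0$ contributes $G_t(w)$, and the pole of $L$ contributes $O(X^{O(K)}T^{-2})$. So this short polynomial is within $O(e^{-K/2})+o(1)$ of $G_t(w)$ in $L^2$. This holds for every form of period 1 in $\mathcal M_k$.

*The part $f^*$.* By truncation, (11) and Lemma 5.2, one tame polynomial approximates both $\mathcal F_x(w)$ and the contribution of $f^*$ to $G_t(w)$. The same $\delta$ serves for finitely many $w$. Lemma 5.3 and the Cramér–Wold device show that the limit laws agree.

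*The part $f_0$.* We show that its contribution $G^0_t(w)$ tends to 0 in probability. By linearity we may assume that $f_0$ is a theta series, or a Hecke eigenform at all large primes. For a finite set $\mathcal P$ of large primes,
$$L(s,f_0)=L(s,f_0^{\mathcal P})\prod_{p\in\mathcal P}L_p(p^{1/2-s}),\qquad f_0^{\mathcal P}=\prod_{p\in\mathcal P}(1-Q_p)f_0 .$$
Here $L_p(\zeta)=1+\lambda_pp^{-1/2}\zeta^\nu+O(1/p)$ on the unit disc, with $\nu\in\{1,2\}$ and $|\lambda_p|\le2$. Also $\sum|\lambda_p|^2/p=\infty$, by Rankin–Selberg theory in the eigenform case.

Let $G_t^{\mathcal P}$ correspond to $f_0^{\mathcal P}$. Truncation, (11) and independence give
$$\limsup\mathbb E_T|G^{\mathcal P}_t(w)|^2\ll\prod_{p\in\mathcal P}\|L_p\|_2^{-2},$$
with norms on the unit circle and a constant independent of $\mathcal P$. By Hölder's inequality and Kronecker's theorem,
$$\limsup\mathbb E_T|G^0_t(w)|^{2/3}\ll\prod_{p\in\mathcal P}\Big(\frac{\|L_p\|_1}{\|L_p\|_2}\Big)^{2/3}=\prod_{p\in\mathcal P}\Big(1-\frac{|\lambda_p|^2}{4p}+O(p^{-3/2})\Big)^{2/3}.$$
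This tends to 0 as $\mathcal P$ grows.

*The bounds (12).* The upper bound follows from (8). By (4) and the case $d=u=v=1$ of (P1),
$$\|\mathcal F_x(2)\|_2^2\gg x\sum_n|a^*(n)|^2\,\frac{W_X(n)}n\longrightarrow\|f^*\|^2>0 .$$
Take a tame $P$ close to $\mathcal F=\mathcal F_x(2)$. Then
$$1\ll|\mathbb E\,\mathcal F\bar P|\le\|\mathcal F\|_1^{1/2}\|\mathcal F\|_2^{1/2}\|P\|_4,$$
so $\|\mathcal F_x(2)\|_1\gg1$ for all small $x$. Finally, $\mathcal F_x(A)=\sqrt{2/A}\,\mathcal F_{xA/2}(2)$. First moments pass to the limit because second moments are bounded. ∎

## 6. Zeros on the line

**Proof of Theorem 1(1).** The upper bound follows from (5). Suppose the lower bound fails along a sequence of $T$. Let $x\log T\to\infty$ so slowly that $x\to0$ and $\mathbb E_T|G_t(0)|\to0$. Shifting the range of $t$ and using (5), we get $\mathbb E_T|G_t(iy)|=o(1+y^2)$, uniformly in $y$.

For fixed $R>1$, Cauchy's formula gives
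$$G_t(2)=\frac1{2\pi i}\Big(\int_{(4)}-\int_{(0)}\Big)G_t(w)\,R^{2-w}e^{(w-2)^2}\frac{dw}{w-2}.$$
Hence $\limsup\mathbb E_T|G_t(2)|\ll R^{-2}$. Letting $R\to\infty$ contradicts (12). ∎

**Proof of Theorem 1(2).** We use the Hardy–Littlewood argument. Let $h=B/\log T$ with $B$ a large constant. For $T\le t\le2T-h$ put
$$I(t)=\int_t^{t+h}\Xi,\qquad J(t)=\int_t^{t+h}|\Xi| .$$
By part (1), (5) and (6),
$$\int J\gg hT\sqrt{\log T},\qquad\int J^2\ll h^2T\log T,\qquad\int|I|\ll T\sqrt h=B^{-1/2}\,hT\sqrt{\log T}.$$
Let $\mathcal S=\{t:J(t)>|I(t)|\}$. For large $B$ we get $\int_{\mathcal S}J\gg hT\sqrt{\log T}$. The Cauchy–Schwarz inequality then gives $|\mathcal S|\gg T$.

For each $t\in\mathcal S$, the function $\Xi$ changes sign in $(t,t+h)$. So there are at least $|\mathcal S|/h\gg T\log T$ sign changes. ∎

## 7. Zeros off the line

**Proposition 7.1.** *With positive probability, the limit $G$ in Proposition 5.4 has a zero and is not identically zero.*

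*Proof.* Suppose instead that $G$ is almost surely either zero-free or identically zero.

**Step 1: rotating the large primes.** Fix a small $\delta>0$. Put $Z=X^\delta$ and $\ell=\log(1/\delta)$. Let $\mathcal A_j$ be the set of integers with exactly $j$ prime factors $>Z$, counted with multiplicity. Let $\mathcal F_{x,j}$ be the part of $\mathcal F_x$ supported on $\mathcal A_j$.

Along a further subsequence, the $\mathcal F_{x,j}$ converge jointly in law to holomorphic functions $H_j$. By (8),
$$\mathbb E|H_j(w)|^2\ll e^{-2j\delta\operatorname{Re}w}.\tag{13}$$
So $H(w,\zeta)=\sum_jH_j(w)\zeta^j$ is almost surely holomorphic for $\operatorname{Re}w>1$ and $|\zeta|<e^\delta$. If $|\zeta|=1$, multiplying every $\omega(p)$ with $p>Z$ by $\zeta$ preserves the law of $\omega$. Hence $H(\cdot,\zeta)$ has the law of $G$.

**Step 2: two moment bounds.** We claim that
$$\mathbb E|H_0(2)|^2\ll\delta\ell,\qquad\sum_j9^j\,\mathbb E|H_j(2)|^2\ll\delta^{-C_1},\tag{14}$$
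with constants independent of $\delta$.

Apply Lemma 5.1 with $Z^J=\sqrt{N_i}$, and then let $Y\to\infty$. This gives $\limsup\mu_{N_i}(\mathcal A_0)\ll\min(1,\delta2^{-i})$, a bound that is trivial when $Z>N_i^{\eta/2}$. The first claim follows from (10).

For the second claim, let $N=N_i$ and let $n\le N^2$ lie in $\mathcal A_j$. Let $d$ be the product of the $\lfloor\eta j/4\rfloor$ smallest prime factors $>Z$ of $n$. Then $d\le N^{\eta/2}$, and $9^j\le C_1^{1+\Omega(d)}$, where $C_1=9^{4/\eta}$ and $\Omega$ counts prime factors.

By (9), the $n$ for which $d$ is not squarefree have measure $O(1/Z)$. Their contribution vanishes in the limit, since $j$ is bounded on each block. Applying (9) to the remaining $n$ gives
$$\sum_j9^j\mu_N(\mathcal A_j)\ll\prod_{Z<p\le N}\Big(1+\frac{C_1}p\Big)+o(1)\ll(1+2^i/\delta)^{C_1}.$$
Sum over the blocks as in (10), first with finitely many $j$. This proves (14).

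**Step 3: a winding number.** By (13) and the Borel–Cantelli lemma, almost surely
$$\sum_{j\ge1}|H_j(A)|\le e^{-\delta A/2}\quad\text{for all large integers }A .$$
So, up to a null set, the event
$$\mathcal B=\Big\{\limsup_{A\to\infty,\ A\in\mathbb N}\sqrt A\,|H(A,\zeta)|>0\Big\}$$
is the same for all $|\zeta|\le1$. Its probability is determined by the law of $G$, and so does not depend on $\delta$. It is positive by (12) and the Paley–Zygmund inequality.

On $\mathcal B$, no $H(\cdot,\zeta)$ with $|\zeta|=1$ vanishes identically. By our supposition, these functions are almost surely zero-free for a countable dense set of $\zeta$. By Hurwitz's theorem they are then zero-free for all $|\zeta|=1$. The winding number of $H(w,\cdot)$ on the unit circle is therefore independent of $w$.

On $\mathcal B$ there is an $A$ with $|H_0(A)|>\sum_{j\ge1}|H_j(A)|$, so this winding number is 0. Thus, almost surely on $\mathcal B$, the function $H(2,\cdot)$ has no zero in the closed unit disc.

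**Step 4: the contradiction.** Put $u(\zeta)=\ell^{-1}\log|H(2,\zeta)|$. By (14), this extends to a subharmonic function on $|\zeta|<3$. As $\delta\to0$, the following hold on $\mathcal B$ outside an event of probability $o(1)$:

* $u(0)\le-\frac14$;
* $u\le C_1$ on $|\zeta|\le2$;
* $u\ge-\ell^{-1/2}$ on all but a proportion $o(1)$ of the unit circle.

The first two follow from (14) and Markov's inequality. For the third, note that for $|\zeta|=1$ the law of $H(2,\zeta)$ on $\mathcal B$ depends on neither $\delta$ nor $\zeta$, and has no atom at 0. Then use Fubini's theorem and Markov's inequality.

Take a realization with these three properties. On $|\zeta|<2$, the function $C_1-u$ is the sum of a nonnegative harmonic function and a Green potential. Harnack's inequality and the formula for the Green function give
$$\|C_1-u\|_{L^2(|\zeta|=1)}\ll\min_{|\zeta|=1}\big(C_1-u(\zeta)\big)\ll1 .$$
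By the Cauchy–Schwarz inequality, the mean of $u$ on the unit circle is therefore at least $-o(1)$. But $u$ is harmonic on the closed unit disc by Step 3. So this mean equals $u(0)\le-\frac14$, a contradiction. ∎

**Proof of Theorem 1(3).** If the assertion fails, there is a scaling sequence along which the number of zeros in question is $o(T/x)$. Pass to a limit $G$.

By Proposition 7.1, there is an open disc $D$, with compact closure in $\operatorname{Re}w>1$, in which $G$ has an isolated zero with positive probability. By Hurwitz's theorem this is an open condition. So $G_t$ has a zero in $D$ for a set of $t\in[T+1,2T-1]$ of measure $\gg T$.

Each such zero gives a zero of $L$ with real part $>\frac12+x$ and ordinate in $[T,2T]$. Each zero of $L$ arises from a set of $t$ of measure $O(x)$. Hence there are $\gg T/x$ such zeros, a contradiction. ∎

Corollary 3 is immediate. Corollary 2 follows because none of the forms listed is Eulerian. For $\zeta_\alpha$, take $f=\theta^\alpha$. It is symmetric, its weight $k=\alpha/2$ is less than 1 and different from $\frac12$, and $L(s,f)=\zeta_\alpha(s+\frac{k-1}2)$.
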